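\documentclass[reqno,a4paper,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[in]{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\labelenumi}{\textnormal{(\roman{enumi})}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Foldings of closed hyperbolic manifolds]{Foldings of closed hyperbolic manifolds along strata of arbitrary codimension}
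\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct deformations of closed hyperbolic $n$-manifolds in the group $\SO(n+1,1)$ whose bending loci have strata of any prescribed codimension $m\le n$. To the best of our knowledge, in dimensions $4$ and higher such deformations were known only for $m=1$ (bending) and $m=2$ (stamping, or generalized bending). Our deformations exist on a finite cover of every closed arithmetic manifold of the simplest type. They depend rationally on a parameter, and the cover can be chosen so that they stay convex cocompact up to bending angles arbitrarily close to~$\pi$. We also prove that the number~$m$ is determined by the holonomy representation, and that nearby representations cannot have a smaller one. Hence the new deformations cannot be approximated by deformations with simpler bending loci, even after passing to finite covers. The same construction yields deformations of anti-de Sitter spacetimes.
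\end{abstract}

\maketitle

\section{Introduction}

Let $\HH^n$ be the hyperbolic space of dimension $n\ge 3$, which we regard as a hyperplane in~$\HH^{n+1}$, and let $G=\SO_0(n+1,1)$ be the group of orientation preserving isometries of~$\HH^{n+1}$. The letter~$\Gamma$ will stand for the fundamental group of a closed orientable hyperbolic $n$-manifold, so that $\Gamma\subset\SO_0(n,1)\subset G$. All deformations of~$\Gamma$ in $\SO_0(n,1)$ are conjugations. In the larger group~$G$ there may be non-trivial deformations, and the small ones are the holonomies of flat conformal structures on~$\HH^n/\Gamma$.

A \textit{folding} is a map $f\colon\HH^n\to\HH^{n+1}$ that is isometric on each of a locally finite family of polyhedra covering~$\HH^n$. The creases of~$f$ form a piecewise totally geodesic hypersurface, and the largest codimension in~$\HH^n$ of a stratum of this hypersurface will be called the \textit{depth} of~$f$. The depth of a representation $\rho\colon\Gamma\to G$ is the least depth of a folding that is $\rho$-equivariant on a subgroup of finite index. Formal definitions are collected in Section~\ref{section_defin}.

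Deformations of depth~$1$ are the \textit{bendings} along disjoint totally geodesic hypersurfaces. In arbitrary dimension they were studied by Johnson and Millson~\cite{JM87} and by Kourouniotis~\cite{Kou85}. Johnson and Millson also discovered that, for $n\ge 4$, the sum of the infinitesimal bendings along two intersecting hypersurfaces can fail to be integrable. Nevertheless, creases may meet. When several of them meet along a closed submanifold of codimension~$2$, the folding is governed by a spherical polygon, and flexing the polygon gives a deformation of depth~$2$. Constructions with such a branching locus are known as \textit{stampings} or \textit{generalized bendings}; see Apanasov~\cite{Apa90}, Kapovich's survey~\cite{Kap08}, and the paper of Monclair, Schlenker and Tholozan~\cite{MST23}. Recently Monroe~\cite{Mon26} has studied branched bending along complexes of $(n-1)$-dimensional faces meeting in $(n-2)$-dimensional loci. In dimension~$3$ more is known, partly because the pieces between the creases can be deformed as well; see~\cite{Apa92}, \cite{Tan93}, \cite{Kap94}, \cite{BS07}, \cite{MST23}.

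These works leave open whether, in dimensions~$4$ and higher, one can fold a closed manifold along strata of codimension~$3$ or more. We know of no such example in the literature. There are two obstacles. Transversally to a stratum of codimension~$m$, a family of foldings is a flexible polyhedron in the sphere~$\bS^m$ that starts from a subdivided great sphere. While polygons flex easily, flexible polyhedra with $m\ge 3$ are exceptional. Besides, the strata must close up in a compact manifold, meeting everywhere at exactly the angles that flexibility requires. We shall overcome both obstacles for all~$m$ and~$n$.

\begin{theorem}\label{theorem_main}
Let $M$ be a closed arithmetic hyperbolic manifold of the simplest type of dimension $n\ge 3$, let $1\le m\le n$, and let $u_0>0$. Then there exist a subgroup $\Gamma\subset\pi_1(M)$ of finite index and representations $\rho_u\colon\Gamma\to G$, $u\in\R$, with the following properties:
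\begin{enumerate}
\item The matrices $\rho_u(\gamma)$ are rational functions of~$u$, and $\rho_0$ is the inclusion.
\item For $u\ne 0$, the depth of~$\rho_u$ is exactly~$m$. It is attained on a folding with $m$ families of creases, whose bending angles are $\pm2\arctan(\lambda_ju)$, $j=1,\ldots,m$. The numbers $0<\lambda_1<\cdots<\lambda_m$ do not depend on~$u_0$.
\item For $u\ne 0$ and for any subgroup $\Gamma'\subset\Gamma$ of finite index, the restriction $\rho_u|_{\Gamma'}$ has a neighbourhood in $\Hom(\Gamma',G)$ that contains no representation of depth less than~$m$.
\item For $|u|\le u_0$, the representation~$\rho_u$ is faithful and convex cocompact.
\end{enumerate}
\end{theorem}

Manifolds of the simplest type exist in every dimension; their definition is recalled in Section~\ref{section_arith}. For $m=n$, the crease pattern has isolated vertices, and by~(ii) and~(iii) they cannot be avoided.

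\begin{cor}\label{cor_main}
For every $n\ge 3$, there is a closed hyperbolic $n$-manifold with flat conformal structures, arbitrarily close to the hyperbolic one, whose holonomies are not limits of representations of depth less than~$n$. In particular, they are not limits of bendings. The same is true in every finite cover.
\end{cor}

\begin{proof}
Apply Theorem~\ref{theorem_main} with $m=n$. By the Ehresmann--Thurston principle (see~\cite{Gol88}), for small~$u$ the representation~$\rho_u$ is the holonomy of a flat conformal structure on $\HH^n/\Gamma$ that tends to the hyperbolic one as $u\to 0$. Property~(iii) gives the rest.
\end{proof}

Properties (ii) and (iii) rest on a statement that does not involve arithmetic. Call a folding \textit{thick} if each maximal piece on which it is isometric has at least three points at infinity.

\begin{theorem}\label{theorem_semi}
Suppose that a representation $\rho\colon\Gamma\to G$ admits a thick equivariant folding~$f$. Then $\depth\rho=\depth f$, and $\depth\rho'\ge\depth f$ for all representations~$\rho'$ sufficiently close to~$\rho$.
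\end{theorem}

Several ingredients of the proofs have appeared before. For $m=2$, our local model is the vertex of the Miura fold~\cite{Miu85}. In general, it is a special case of the flexible spherical cross-polytopes of the simplest type found by Gaifullin~\cite{Gai14}, who also proved that suitable cross-polytopes of this type start from a subdivided great sphere and are embedded near this position~\cite[Sect.~5]{Gai15}. We verify directly the properties of the model that we need. Controlling intersections of hyperplanes by congruences is a classical device, see~\cite{Mil76}, \cite{BHW11}, and closed manifolds with a prescribed pattern of \textit{orthogonal} hypersurfaces were built by Charney and Davis~\cite{CD95}. Comparison of equivariant Lipschitz maps along maximally stretched geodesics is due to Thurston; see Gu\'eritaud and Kassel~\cite{GK17}. What is new here is the rule that assembles oblique, refracting creases into a consistent pattern on a closed manifold, together with Theorem~\ref{theorem_semi}.

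The rule is described in Section~\ref{section_rule} for an abstract system of hyperplanes. In Section~\ref{section_arith} we find such systems in arithmetic manifolds and compute the depth of the resulting foldings. Section~\ref{section_discrete} shows that these foldings are thick quasi-isometric embeddings. In Section~\ref{section_semi} we prove Theorem~\ref{theorem_semi}. In Section~\ref{section_defo} we deduce Theorem~\ref{theorem_main} and treat the anti-de Sitter case.

\section{Definition of foldings and of their depth}\label{section_defin}

We put $V=\R^{n,1}$ and $W=V\oplus\R\bn$, where $\bn$ is a unit spacelike vector orthogonal to~$V$. The spaces $\HH^n\subset V$ and $\HH^{n+1}\subset W$ are the upper sheets of the hyperboloids $\langle x,x\rangle=-1$, so that $\cosh d(x,y)=-\langle x,y\rangle$. The tangent space of~$\HH^n$ at~$x$ is the Euclidean space $x^\bot\subset V$. Isometries of~$V$ are extended to~$W$ by fixing~$\bn$. A distance preserving map from a convex subset of~$\HH^n$ to~$\HH^{n+1}$ extends to a linear isometric map of the span of this subset.

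Points at infinity are represented by future null vectors. The \textit{convex hull} of a set of points at infinity consists of all $x\in\HH^n$ that are finite sums of null vectors representing points of this set. In the Klein model this is the ordinary convex hull, intersected with the open ball. By Minkowski's theorem on extreme points, \textit{a closed convex set with no extreme points in~$\HH^n$ is the convex hull of its points at infinity}.

\begin{defin}
A map $f\colon\HH^n\to\HH^{n+1}$ is a \textit{folding} if $\HH^n$ is the union of a locally finite family of closed convex $n$-dimensional polyhedra, possibly unbounded, on each of which $f$ preserves distances. A \textit{chamber} of~$f$ is a set with non-empty interior of the form
$$
C_g=\{x\in\HH^n\mid f(x)=gx\},
$$
where $g\colon V\to W$ is a linear isometric map.
\end{defin}

A folding is $1$-Lipschitz. Therefore, if it agrees with~$g$ at two points, then it agrees with~$g$ on the segment between them. Thus chambers are closed and convex. Each of the polyhedra lies in exactly one chamber, and each chamber is a union of the polyhedra. So the chambers form a locally finite cover of~$\HH^n$. We shall say that a segment or a geodesic is \textit{unbent} if $f$ preserves distances on it.

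\begin{lem}\label{lem_unbent}
Let $x$ be an interior point of an unbent segment~$[yz]$. Then every chamber containing~$x$ contains~$[yz]$.
\end{lem}

\begin{proof}
We have $x=\alpha y+\beta z$ and $f(x)=\alpha f(y)+\beta f(z)$ with $\alpha,\beta>0$. Suppose that $x\in C_g$. Since $f$ is $1$-Lipschitz, every $p\in C_g$ satisfies
$$
-\langle gp,f(y)\rangle\le-\langle p,y\rangle,\qquad -\langle gp,f(z)\rangle\le-\langle p,z\rangle.
$$
The sum of these inequalities with the weights~$\alpha$ and~$\beta$ is an equality, because $f(x)=gx$. Hence both are equalities for all $p\in C_g$, and then, by linearity, for all $p\in V$. Taking $p=y$, we get $-\langle gy,f(y)\rangle=1$, that is, $f(y)=gy$. Likewise, $f(z)=gz$.
\end{proof}

Denote by $L_x(f)$ the set of all tangent vectors at~$x$ to unbent segments having~$x$ in their interiors, together with the zero vector. Let $C$ be any chamber containing~$x$. By Lemma~\ref{lem_unbent}, $L_x(f)$ is the tangent space of the face of~$C$ whose relative interior contains~$x$. In particular, it is a linear subspace of~$x^\bot$.

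\begin{defin}
The \textit{depth} of a folding~$f$ is $\depth f=\max_x\codim L_x(f)$. The \textit{depth} of a representation $\rho\colon\Gamma\to G$ is the least depth of a folding~$f$ such that $f(\gamma x)=\rho(\gamma)f(x)$ for all~$\gamma$ in some subgroup of finite index. If there is no such folding, then $\depth\rho=\infty$.
\end{defin}

\begin{lem}\label{lem_hull}
Suppose that $\depth f\le l\le n-1$. Let $C$ be a chamber of~$f$, and let $A\subset\HH^n$ be a plane of dimension at least $l+1$. Then $C\cap A$ is the convex hull of its points at infinity. In particular, $f$ is thick.
\end{lem}

\begin{proof}
At any point $x\in C\cap A$, the spaces $L_x(f)$ and $T_xA$ have a common non-zero vector. So $x$ is not an extreme point of $C\cap A$. For $A=\HH^n$, we see that $C$ has at least $n+1$ points at infinity.
\end{proof}

\section{The folding rule}\label{section_rule}

Fix pairwise orthogonal spacelike vectors $e_1,\ldots,e_m\in V$, and denote their span by~$E$. A \textit{label} is a row $\delta=(\delta_1,\ldots,\delta_m)$ of signs~$\pm1$. For $j=1,\ldots,m$, we put
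$$
\mu_j(\delta)=\delta_1e_1+\cdots+\delta_je_j,\qquad D_j=\langle e_1,e_1\rangle+\cdots+\langle e_j,e_j\rangle,
$$
and we denote by $\varphi_j\delta$ the label obtained from~$\delta$ by changing the first $j$ signs. The involutions~$\varphi_j$ commute. For $i\le j$, we have
\begin{gather}
\langle\mu_i(\delta),\mu_j(\delta)\rangle=\langle\mu_i(\delta),\mu_i(\delta)\rangle=D_i,\label{eq_gram}\\
\mu_i(\varphi_j\delta)=-\mu_i(\delta),\qquad \mu_j(\varphi_i\delta)=\mu_j(\delta)-2\mu_i(\delta).\label{eq_flip}
\end{gather}
Let $\CM\subset E$ be the finite set of all vectors~$\mu_j(\delta)$. For a spacelike vector $a\in V$, we put $H_a=a^\bot\cap\HH^n$.

\begin{defin}\label{defin_adm}
An \textit{admissible system} is a set~$\CA$ of spacelike vectors of~$V$, with a \textit{type} $\bar a\in\CM$ assigned to each $a\in\CA$, such that:
\begin{enumerate}
\item Every compact set meets~$H_a$ for only finitely many $a\in\CA$. If $a\in\CA$, then $-a\in\CA$ and $\overline{-a}=-\bar a$.
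\item If $H_a\cap H_b\ne\emptyset$, then $\langle a,b\rangle=\langle\bar a,\bar b\rangle$.
\item If $H_a\cap H_b\ne\emptyset$, $\bar a=\mu_i(\delta)$, and $\bar b=\mu_j(\delta)$ with $i<j$, then $b-2a$ belongs to~$\CA$ and has type $\bar b-2\bar a$.
\end{enumerate}
\end{defin}

Let $\CA$ be an admissible system. For a point $x\in\HH^n$, the set $\CA_x=\{a\in\CA\mid x\in H_a\}$ lies in the Euclidean space~$x^\bot$. By~(ii), the map $a\mapsto\bar a$ extends to a linear isometric embedding of the span of~$\CA_x$ into~$E$. In particular, this map is injective on~$\CA_x$, and each hyperplane of the system corresponds to exactly two vectors~$\pm a$.

Denote by $S(x,\delta)$ the set of all~$j$ such that $\CA_x$ contains a vector of type~$\mu_j(\delta)$, and denote this vector by $a_j(x,\delta)$. For fixed $x$ and~$\delta$, these vectors are linearly independent, since so are their types.

\begin{lem}\label{lem_S}
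If $i\in S(x,\delta)$, then $S(x,\varphi_i\delta)=S(x,\delta)$. For $j$ in this set, we have
$$
a_j(x,\varphi_i\delta)=\begin{cases}-a_j(x,\delta)&\text{if $j\le i$,}\\ a_j(x,\delta)-2a_i(x,\delta)&\text{if $j\ge i$.}\end{cases}
$$
\end{lem}

\begin{proof}
Take $j\in S(x,\delta)$. By conditions~(i) and~(iii) and formulae~\eqref{eq_flip}, the vector on the right belongs to~$\CA_x$ and has type $\mu_j(\varphi_i\delta)$. Hence $S(x,\delta)\subset S(x,\varphi_i\delta)$. The opposite inclusion follows by interchanging $\delta$ and~$\varphi_i\delta$.
\end{proof}

Let $r_w$ be the reflection of~$W$ in the hyperplane~$w^\bot$. For $u\in\R$ and a spacelike vector $a\in V$, we put
$$
R(a)=R_u(a)=r_{\bn+ua}\,r_{\bn}\in G.
$$
This is a rotation about~$H_a$ by the angle $2\arctan(u|a|)$. Since
\begin{equation}\label{eq_conj}
r_{\bn}\,r_{\bn+ua}\,r_{\bn}=r_{\bn-ua},
\end{equation}
we have $R(-a)=R(a)^{-1}$.

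\begin{lem}\label{lem_R}
Suppose that $a$ and~$b$ are spacelike and $\langle a,b\rangle=\langle a,a\rangle$. Then
\begin{gather}
R(a)\,R(b-2a)\,R(a)\,R(-b)=1,\label{eq_close}\\
R(a)\bigl(\bn+u(b-2a)\bigr)=\bn+ub.\label{eq_axis}
\end{gather}
\end{lem}

\begin{proof}
Put $v=b-a$ and $p=\bn+ua$. The vector~$v$ is orthogonal to $a$, $\bn$, and~$p$. By~\eqref{eq_conj},
$$
R(a)R(v-a)=r_p\,r_{p-uv},\qquad R(v+a)R(-a)=r_{p+uv}\,r_p.
$$
The right-hand sides are equal, because $r_p(p-uv)=-(p+uv)$. This is~\eqref{eq_close}. Further, $r_{\bn}$ takes $\bn+u(v-a)$ to $-p+uv$, and $r_p$ takes the latter vector to $p+uv=\bn+ub$.
\end{proof}

The hyperplanes~$H_a$, $a\in\CA$, cut~$\HH^n$ into closed convex polyhedra, which we call \textit{cells}. We want to give each cell a \textit{state} $(\delta,g)$, consisting of a label~$\delta$ and an isometry $g\in G$, according to the following rule.

\smallskip
\noindent\textbf{Rule.} Let $P$ and~$P'$ be cells with a common facet, and let $(\delta,g)$ be the state of~$P$. If the facet lies in a hyperplane~$H_a$ with $\bar a=\mu_j(\delta)$, then we call it a \textit{crease of index}~$j$, and the state of~$P'$ is $(\varphi_j\delta,\,gR(a))$. Otherwise the state of~$P'$ is $(\delta,g)$.
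\smallskip

Notice that $j$ and~$a$ are determined by the facet and by~$\delta$. By~\eqref{eq_flip}, crossing the facet back restores the original state. Geometrically, a crease passes straight through the creases of greater index and is refracted by the creases of smaller index.

\begin{theorem}\label{theorem_rule}
Fix a cell~$P_0$ and a label~$\delta_0$. There is a unique assignment of states $(\delta(P),g_u(P))$ to the cells that obeys the rule and gives~$P_0$ the state $(\delta_0,1)$. The labels do not depend on~$u$. The formula $f_u(x)=g_u(P)x$, $x\in P$, defines a folding.
\end{theorem}

\begin{proof}
The complement of the faces of codimension at least~$3$ is simply connected. So it is enough to check that every state is restored after a circuit around a face of codimension~$2$. Let $x$ be a point in the relative interior of such a face. Then $\CA_x$ spans a two-dimensional space. When the current label is~$\delta$, a hyperplane through~$x$ acts as a crease exactly if it is one of the hyperplanes $H_{a_j(x,\delta)}$, $j\in S(x,\delta)$. By Lemma~\ref{lem_S}, the set $S=S(x,\delta)$ does not change during the circuit. It has at most two elements.

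If $S=\emptyset$, then the state never changes. If $S=\{j\}$, then we cross one hyperplane twice, with opposite vectors, and the state is restored.

Suppose that $S=\{i,j\}$, where $i<j$. The vector~$a_i$ changes only its sign, so the hyperplane~$H_{a_i}$ acts as a crease throughout. It divides the circuit into two halves. Inside each half, the vector~$a_j$ changes only its sign, so each half contains exactly one crease of index~$j$. Since the steps of the rule are invertible, we may begin the circuit just before a crease of index~$i$. Let $(a,b)$ be the value of the pair $(a_i,a_j)$ at this moment. By Lemma~\ref{lem_S}, the pair changes as follows:
$$
(a,b)\xrightarrow{\ \varphi_i\ }(-a,b-2a)\xrightarrow{\ \varphi_j\ }(a,2a-b)\xrightarrow{\ \varphi_i\ }(-a,-b)\xrightarrow{\ \varphi_j\ }(a,b).
$$
The label is restored, and $g$ is multiplied on the right by $R(a)R(b-2a)R(a)R(-b)$. By~\eqref{eq_gram} and condition~(ii), we have $\langle a,b\rangle=\langle a,a\rangle$. Hence this product is trivial by~\eqref{eq_close}.

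Any two cells containing a point~$y$ are joined by a sequence of cells in which only hyperplanes through~$y$ are crossed. The corresponding rotations fix~$y$. Therefore $f_u$ is well defined.
\end{proof}

\begin{remark}
If $m=n$ and $\CA=\CM$, then the creases cut~$\HH^n$ into $2^n$ simplicial cones with a common apex. The link of the apex is folded into a flexible cross-polytope in~$\bS^n$, and the tangents of the halves of its bending angles are $\pm u\sqrt{D_j}$. Proportionality of these tangents is the defining feature of the cross-polytopes of the simplest type in~\cite{Gai14}, \cite{Gai15}. Our special case is singled out by the integer coefficients in~\eqref{eq_flip}, which will allow us to close up the pattern.
\end{remark}

\begin{lem}\label{lem_equiv}
Let $\Gamma_1\subset\SO_0(n,1)$ be a group that preserves~$\CA$ and the types of all its vectors. Then there are a subgroup $\Gamma\subset\Gamma_1$ of index at most~$2^m$ and representations $\rho_u\colon\Gamma\to G$ such that $f_u$ is $\rho_u$-equivariant for all~$u$. They depend rationally on~$u$, and $\rho_0$ is the inclusion.
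\end{lem}

\begin{proof}
By Theorem~\ref{theorem_rule}, there are exactly $2^m$ labellings of the cells that obey the rule. The group~$\Gamma_1$ permutes them. Let $\Gamma$ be the stabilizer of the labelling $\delta(P)$, and take $\gamma\in\Gamma$. Since $R(\gamma a)\gamma=\gamma R(a)$, the functions $P\mapsto g_u(\gamma P)\gamma$ and $P\mapsto g_u(P)$ satisfy the same recurrence. Hence, for all cells~$P$,
$$
g_u(\gamma P)\,\gamma=\rho_u(\gamma)\,g_u(P),\qquad\text{where}\quad\rho_u(\gamma)=g_u(\gamma P_0)\,\gamma.
$$
It follows that $\rho_u$ is a homomorphism and that $f_u$ is equivariant. Finally, $g_u(P)$ is a finite product of rotations~$R_u(a)$, which are rational in~$u$ and trivial for $u=0$.
\end{proof}

\section{Arithmetic systems}\label{section_arith}

Let $k\subset\R$ be a totally real number field with ring of integers~$\CO$. Let $V_k$ be an $(n+1)$-dimensional quadratic space over~$k$ such that $V_k\otimes_k\R=V$ has signature $(n,1)$, and the conjugate of the form under every other embedding $\sigma\colon k\to\R$ is positive definite. Choose an orthogonal basis $e_0,e_1,\ldots,e_n$ of~$V_k$ such that $e_0$ is timelike and all $\langle e_i,e_i\rangle$ belong to~$\CO$. Let $\Lambda$ be the $\CO$-module spanned by this basis. A hyperbolic manifold~$M$ is \textit{arithmetic of the simplest type} if, for some such data, $\pi_1(M)$ is conjugate to a group commensurable with the stabilizer of~$\Lambda$ in $\SO_0(n,1)$. It is closed if and only if $V_k$ contains no non-zero isotropic vector. From now on we assume that this is the case.

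We use the vectors $e_1,\ldots,e_m$ to define the set $\CM\subset\Lambda$. For an integer $N\ge 3$, distinct elements of~$\CM$ are distinct modulo~$N\Lambda$. Put
$$
\CA(N)=\bigl\{a\in\Lambda\bigm| a-\bar a\in N\Lambda\text{ and }\langle a,a\rangle=\langle\bar a,\bar a\rangle\text{ for some }\bar a\in\CM\bigr\}.
$$
This set and the types~$\bar a$ are preserved by the principal congruence subgroup~$\Gamma(N)$, which consists of all $\gamma\in\SO_0(n,1)$ that preserve~$\Lambda$ and act trivially on $\Lambda/N\Lambda$.

\begin{lem}\label{lem_sparse}
Let $r>0$. For all sufficiently large~$N$, the system $\CA(N)$ is admissible, and $\langle a,b\rangle=\langle\bar a,\bar b\rangle$ whenever the hyperplanes $H_a$ and~$H_b$ of this system meet the same ball of radius~$r$.
\end{lem}

\begin{proof}
The number $t=\bigl(\langle a,b\rangle-\langle\bar a,\bar b\rangle\bigr)/N$ belongs to~$\CO$. If $H_a$ and~$H_b$ meet the same ball of radius~$r$, then $|\langle a,b\rangle|\le D_m\cosh 2r$. Hence $|t|\le(1+\cosh 2r)D_m/N$. For the other embeddings, the Cauchy--Schwarz inequality gives $|\sigma(t)|\le 2\sigma(D_m)/N$. Thus, for large~$N$, all conjugates of the algebraic integer~$t$ are less than~$1$ in absolute value, and so $t=0$.

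In particular, condition~(ii) in Definition~\ref{defin_adm} holds. In the situation of condition~(iii), the vector $b-2a$ is congruent to $\bar b-2\bar a\in\CM$, and by~(ii) these two vectors have the same scalar square. So (iii) holds too. The vectors $a\in\CA(N)$ such that $H_a$ meets a given compact set are bounded in~$V$, and their conjugates are bounded because the conjugate forms are definite. Hence there are finitely many of them. The symmetry in~(i) is obvious.
\end{proof}

Let $f_u$ be a folding obtained from an admissible system $\CA=\CA(N)$ by Theorem~\ref{theorem_rule}.

\begin{lem}\label{lem_depth}
If $u\ne 0$, then $\depth f_u=m$.
\end{lem}

\begin{proof}
For every point~$x$, the set~$\CA_x$ spans a space of dimension at most~$m$. A cell containing~$x$ contains short segments through~$x$ in all directions orthogonal to~$\CA_x$. Hence $\depth f_u\le m$.

Let $o\in\HH^n$ be the point proportional to~$e_0$. Then $\CA_o=\CM$, and the cells containing~$o$ correspond to the cones into which the hyperplanes~$\mu^\bot$, $\mu\in\CM$, cut the space~$o^\bot$. Fix~$j$, and move in~$o^\bot$ along a generic line parallel to~$e_j$. This line is parallel to all hyperplanes $\mu_i(\delta)^\bot$ with $i<j$, so we cross no crease of index less than~$j$. By~\eqref{eq_flip}, the vector $\mu_j(\delta)$ given by the current label changes only its sign. The line meets the hyperplane orthogonal to this vector, and there we cross a crease of index~$j$. Thus there are two cells $P,P'\ni o$ such that $g_u(P')=g_u(P)R(a_j)$, where $a_j=\pm e_1\pm\cdots\pm e_j$.

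If $v\in L_o(f_u)$, then $g_u(P)v=g_u(P')v$ by Lemma~\ref{lem_unbent}. Hence $R(a_j)v=v$. As $u\ne 0$, this means that $v$ is orthogonal to~$a_j$. The vectors $a_1,\ldots,a_m$ are linearly independent, so $\codim L_o(f_u)\ge m$.
\end{proof}

\section{Discreteness}\label{section_discrete}

We shall use the local-to-global principle for quasi-geodesics~\cite[Ch.~3]{CDP90} in the following form. For every $c\ge 0$ there is an $r>0$ such that any path~$\ell$ in a hyperbolic space satisfying
$$
|s-t|-c\le d(\ell(s),\ell(t))\le|s-t|\qquad\text{for }|s-t|\le r
$$
is a quasi-geodesic, with constants depending only on~$c$.

\begin{theorem}\label{theorem_qi}
Let $u_0>0$. If $N$ is sufficiently large, then the foldings~$f_u$ obtained from $\CA(N)$ are thick for all~$u$ and are quasi-isometric embeddings for $|u|\le u_0$.
\end{theorem}

We first derive this theorem from two lemmas. An admissible system will be called \textit{central} if all its hyperplanes have a common point.

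\begin{lem}\label{lem_cone}
Any folding~$f_u$ obtained from a central admissible system satisfies
$$
d(f_u(x),f_u(y))\ge d(x,y)-\log(1+u^2D_m),\qquad x,y\in\HH^n.
$$
\end{lem}

\begin{lem}\label{lem_ball}
Let $r$ and~$N$ be as in Lemma~\ref{lem_sparse}, and let $B$ be an open ball of radius~$r$. Then there is a central admissible system $\CB\subset\CA(N)$, with the same types, that contains all $a\in\CA(N)$ such that $H_a$ meets~$B$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{theorem_qi}]
We choose a large~$r$, and then take~$N$ as in Lemma~\ref{lem_sparse}. Inside a ball~$B$ of radius~$r$, the systems $\CA(N)$ and~$\CB$ have the same hyperplanes with the same types. So $f_u|_B$ coincides, up to an isometry of~$\HH^{n+1}$, with the restriction of a folding obtained from~$\CB$. By Lemma~\ref{lem_cone}, for $|u|\le u_0$ the image of any geodesic satisfies the hypothesis of the local-to-global principle with $c=\log(1+u_0^2D_m)$. If $r$ is large enough, it follows that $f_u$ is a quasi-isometric embedding.

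Every chamber contains a cell. Hence, to prove thickness, it is enough to show that every cell~$P$ has at least three points at infinity. If $P$ has no vertices, then it is the convex hull of its points at infinity, and there are at least $n+1$ of them.

Suppose that $x$ is a vertex of~$P$. Then $x$ is the only common point of the hyperplanes passing through it. By Lemma~\ref{lem_ball}, every hyperplane of the system at distance less than~$r$ from~$x$ passes through~$x$. So all edges of~$P$ have length at least~$r$. The set~$\CA_x$ is isometric to a subset of the finite set~$\CM$. So the angle between any two edges of~$P$ at~$x$ is at least some $\alpha>0$ that depends only on~$\CM$.

There are at least $n\ge 3$ edges at~$x$. Leave~$x$ along three of them, and at each subsequent vertex continue along another edge. We obtain three broken rays in~$P$ of infinite length. Any two of them form a broken line with sides at least~$r$ and angles at least~$\alpha$. Such a line satisfies the hypothesis of the local-to-global principle with a constant~$c$ depending only on~$\alpha$. If $r$ is large enough, it is a quasi-geodesic. Therefore the three rays end at three distinct points at infinity.
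\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_cone}]
Let $o$ be a common point of the hyperplanes. All isometries $g_u(P)$ fix~$o$. Hence $f_u(to+p)=to+F_u(p)$, where $p\in o^\bot$ and $F_u\colon o^\bot\to o^\bot\oplus\R\bn$ is a positively homogeneous piecewise linear map that is isometric on the cone of each cell. Put $\theta=(1+u^2D_m)^{-1/2}$. We claim that
\begin{equation}\label{eq_lower}
|F_u(p)-F_u(p')|\ge\theta\,|p-p'|.
\end{equation}

By Lemma~\ref{lem_S}, the set $S=S(o,\delta(P))$ is the same for all cells~$P$. If it is empty, then $F_u$ is a linear isometry. Otherwise, let $l=\max S$, and put $b(P)=a_l(o,\delta(P))$. When we cross a crease with vector~$a$, the vector $b=b(P)$ is replaced by $b-2a$, and $\langle a,b\rangle=\langle a,a\rangle$. By~\eqref{eq_axis}, the vector
$$
z_u=g_u(P)\bigl(\bn+u\,b(P)\bigr)
$$
does not depend on~$P$. The unit normal $g_u(P)\bn$ to the image of the cone of~$P$ has scalar product~$1$ with~$z_u$, and $|z_u|\le\theta^{-1}$.

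Let $\Phi_u$ be the composition of~$F_u$ with the orthogonal projection onto the hyperplane $z_u^\bot\subset o^\bot\oplus\R\bn$. On each cone, $\Phi_u$ is the restriction of a linear isomorphism that multiplies lengths by at least~$\theta$. These maps and their target depend continuously on~$u$, and $\Phi_0$ is the identity. Hence $\Phi_u$ is a proper map of degree~$1$, all of whose linear pieces preserve the orientation. Every point has finitely many preimages, each of positive local degree, and these degrees sum up to~$1$. So $\Phi_u$ is a homeomorphism. (Compare the covering argument in~\cite[Sect.~5]{Gai15}.) Its inverse is piecewise linear and $\theta^{-1}$-Lipschitz on each piece, hence globally. This proves~\eqref{eq_lower}.

Write $x=(\cosh s)\,o+(\sinh s)\,p$ and $y=(\cosh s')\,o+(\sinh s')\,p'$, where $s,s'\ge 0$ and $p,p'$ are unit vectors. Then
$$
4\sinh^2\frac{d(x,y)}{2}=4\sinh^2\frac{s-s'}{2}+\sinh s\,\sinh s'\,|p-p'|^2.
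$$
The same formula holds for $f_u(x)$ and~$f_u(y)$, with $p,p'$ replaced by $F_u(p),F_u(p')$. By~\eqref{eq_lower}, the map~$f_u$ multiplies the hyperbolic sine of half the distance by at least~$\theta$. It remains to notice that $\theta\sinh t\ge\sinh(t+\log\theta)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_ball}]
Consider the vectors $a\in\CA(N)$ such that $H_a$ meets~$B$. By Lemma~\ref{lem_sparse}, they have the same Gram matrix as their types. Neither~$V_k$ nor~$E$ contains non-zero isotropic vectors. So these vectors and their types satisfy the same linear relations over~$k$, and hence over~$\R$. Thus the map $a\mapsto\bar a$ extends to a linear isometric embedding $T\colon Y\to E$ of their real span~$Y$. Put
$$
\CB=\{a\in\CA(N)\cap Y\mid \bar a=Ta\}.
$$
Since $T$ is linear, $\CB$ inherits from $\CA(N)$ all conditions of Definition~\ref{defin_adm}. The space~$Y$ is positive definite, so $Y^\bot$ meets~$\HH^n$. Any point of this intersection lies on all hyperplanes of~$\CB$.
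\end{proof}

\section{Semicontinuity of the depth}\label{section_semi}

In the two lemmas below, $\rho\colon\Gamma\to G$ is any representation, $f$ is a thick $\rho$-equivariant folding, and $h\colon\HH^n\to\HH^{n+1}$ is a $\rho$-equivariant $1$-Lipschitz map. The function $d(f(x),h(x))$ is $\Gamma$-invariant, so it is bounded by some number~$\Delta$.

The group~$\Gamma$ is cocompact and permutes the locally finite family of chambers of~$f$. Hence the stabilizer~$\Gamma_C$ of a chamber~$C$ acts on~$C$ cocompactly. Its limit set is the set $\partial_\infty C$ of points of~$C$ at infinity, so $\Gamma_C$ is non-elementary. The axis~$\ell$ of a non-trivial element $\gamma\in\Gamma_C$ lies in~$C$. Therefore $\rho(\gamma)$ is loxodromic with axis~$f(\ell)$ and has the same translation length as~$\gamma$. Taking two elements of~$\Gamma_C$ whose axes have no common endpoint, we see that $\rho(\Gamma)$ \textit{fixes no point at infinity}.

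\begin{lem}\label{lem_geod}
The maps $f$ and~$h$ coincide on every complete geodesic that is unbent for~$f$.
\end{lem}

\begin{lem}\label{lem_agree}
Suppose that $h$ preserves distances on the convex hull~$K$ of a set of points at infinity. Then $f$ and~$h$ coincide on~$K$.
\end{lem}

The first lemma serves to prove the second one, and only the second one is used in the following argument.

\begin{proof}[Proof of Theorem~\ref{theorem_semi}]
Suppose that $\rho_i\to\rho$ and $\depth\rho_i\le l$ for all~$i$, where $l\le n-1$. We must show that $\depth f\le l$. The constant sequence $\rho_i=\rho$ is allowed, so this will prove both assertions. Let $f_i$ be a folding of depth at most~$l$ that is $\rho_i$-equivariant on a subgroup $\Gamma_i\subset\Gamma$ of finite index.

1. \textsl{Each $f_i$ is equivariant under the whole group~$\Gamma$.} Take $\gamma\in\Gamma$, and put $f_i'=\rho_i(\gamma)f_i\gamma^{-1}$. The foldings $f_i$ and~$f_i'$ are both equivariant under $\Gamma_i\cap\gamma\Gamma_i\gamma^{-1}$. By Lemma~\ref{lem_hull}, $f_i$ is thick, and every chamber of~$f_i'$ is the convex hull of its points at infinity. By Lemma~\ref{lem_agree}, $f_i=f_i'$ on every such chamber, hence everywhere.

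2. \textsl{Passing to the limit.} Fix a point~$x_0$. For each $\gamma\in\Gamma$, the isometry $\rho_i(\gamma)$ moves the point $f_i(x_0)$ by at most $d(x_0,\gamma x_0)$. If a subsequence of these points converged to a point at infinity, then this point would be fixed by~$\rho(\Gamma)$, which is impossible. So, passing to a subsequence, we may assume that $f_i$ converge locally uniformly to a $\rho$-equivariant $1$-Lipschitz map~$h$.

3. \textsl{Estimating the depth.} Take a point $x\in\HH^n$ and a plane $A\ni x$ of dimension $l+1$. Let $C_i$ be a chamber of~$f_i$ containing~$x$. By Lemma~\ref{lem_hull} and Carath\'eodory's theorem, $x$ lies in the convex hull~$K_i$ of $l+2$ points at infinity of $C_i\cap A$, not necessarily distinct. Passing to a further subsequence, we may assume that these points converge. The convex hull $K\subset A$ of their limits contains~$x$, and every point of~$K$ is a limit of points of~$K_i$. Since $f_i$ preserves distances on~$K_i$, the map~$h$ preserves distances on~$K$. By Lemma~\ref{lem_agree}, so does~$f$.

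The set~$K$ has no extreme points in~$\HH^n$, so $x$ is an interior point of a segment in~$K$. Hence $L_x(f)\cap T_xA\ne0$. This holds for every plane $A\ni x$ of dimension $l+1$. Therefore $\codim L_x(f)\le l$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_geod}]
By Lemma~\ref{lem_unbent}, a complete unbent geodesic lies in a chamber~$C$. First, let $\ell(t)$ be the unit speed axis of an element $\gamma\in\Gamma_C$ with translation length $T>0$. The isometry $\rho(\gamma)$ moves the point $h(\ell(t))$ by at most~$T$, so this point lies on the axis~$f(\ell)$. Thus $h(\ell(t))=f(\ell(\tau(t)))$, where $\tau$ is $1$-Lipschitz and $\tau(t+T)=\tau(t)+T$. Consequently,
\begin{equation}\label{eq_shift}
h(\ell(t))=f(\ell(t+c))\qquad\text{for all }t,
\end{equation}
where $c$ is a constant and $|c|\le\Delta$.

For a non-elementary discrete group, the pairs of endpoints of axes are dense in the square of the limit set, see~\cite{Ebe72}. By continuity, \eqref{eq_shift} holds for every oriented complete geodesic in~$C$, with a constant~$c$ depending on the geodesic. Two geodesics with the same forward endpoint~$\xi$ approach each other. Since $h$ is Lipschitz and $f$ is isometric on~$C$, they have the same constant, which we denote by~$c(\xi)$. Reversing the orientation of a geodesic changes the sign of the constant. Hence $c(\xi)+c(\eta)=0$ for any two distinct points $\xi,\eta\in\partial_\infty C$. As there are at least three such points, all these constants vanish.
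\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_agree}]
Let $g$ be the linear isometric extension of~$h|_K$. Take $x\in K$, and write $x=\xi_1+\cdots+\xi_q$, where the null vectors $\xi_1,\ldots,\xi_q$ represent points of the given set. Let $\xi$ be one of these vectors, and let $x_t$, $t\ge0$, be the unit speed ray from~$x$ to the corresponding point at infinity. This ray lies in~$K$.

The function $t-d(f(x),f(x_t))$ is non-decreasing, since $f$ is $1$-Lipschitz. It is bounded by~$2\Delta$, since $h$ is isometric on the ray. So it has a limit as $t\to\infty$. By the triangle inequality,
$$
|s-t|-d(f(x_s),f(x_t))\to0\qquad\text{as }s,t\to\infty.
$$
As $\Gamma$ is cocompact, there are $t_i\to\infty$ and $\gamma_i\in\Gamma$ such that the rays $t\mapsto\gamma_ix_{t_i+t}$ converge to a complete geodesic. By the last formula and by equivariance, this geodesic is unbent for~$f$. So Lemma~\ref{lem_geod} gives
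$$
\varepsilon_i=d\bigl(f(x_{t_i}),h(x_{t_i})\bigr)=d\bigl(f(\gamma_ix_{t_i}),h(\gamma_ix_{t_i})\bigr)\to0.
$$

Now $d(f(x),h(x_{t_i}))\le t_i+\varepsilon_i$, that is, $-\langle f(x),gx_{t_i}\rangle\le\cosh(t_i+\varepsilon_i)$. The vectors $x_t/\cosh t$ tend to $-\xi/\langle x,\xi\rangle$. Dividing the inequality by $\cosh t_i$ and passing to the limit, we obtain
$$
-\langle f(x),g\xi\rangle\le-\langle x,\xi\rangle.
$$
Summation over $\xi=\xi_1,\ldots,\xi_q$ yields $-\langle f(x),h(x)\rangle\le1$. Hence $f(x)=h(x)$.
\end{proof}

\section{Deformations}\label{section_defo}

\subsection{Deformations in the hyperbolic space}

\begin{proof}[Proof of Theorem~\ref{theorem_main}]
Choose the arithmetic data for~$M$ as in Section~\ref{section_arith}, and put $\lambda_j=\sqrt{D_j}$. Take $N$ so large that $\CA(N)$ is admissible and Theorem~\ref{theorem_qi} applies. Let $f_u$ be the foldings given by Theorem~\ref{theorem_rule}. The group $\Gamma_1=\pi_1(M)\cap\Gamma(N)$ has finite index in~$\pi_1(M)$. Applying Lemma~\ref{lem_equiv} to it, we obtain a subgroup~$\Gamma$ and representations~$\rho_u$ with property~(i).

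A crease of index~$j$ is orthogonal to a vector of length~$\lambda_j$, so its bending angle is $\pm2\arctan(\lambda_ju)$. For $u\ne0$, the folding~$f_u$ has depth~$m$ by Lemma~\ref{lem_depth} and is thick by Theorem~\ref{theorem_qi}. Theorem~\ref{theorem_semi}, applied to~$\Gamma$ and to its subgroups of finite index, gives properties~(ii) and~(iii).

For $|u|\le u_0$, the map~$f_u$ is an equivariant quasi-isometric embedding. Hence the orbit map of~$\rho_u$ is a quasi-isometric embedding of~$\Gamma$ into~$\HH^{n+1}$. So $\rho_u$ is convex cocompact and has finite kernel. The kernel is trivial, since $\Gamma$ is torsion-free. This is property~(iv).
\end{proof}

\subsection{Deformations in the anti-de Sitter space}

Let us keep the system~$\CA(N)$, the labelling, and the group~$\Gamma$, but now put $\langle\bn,\bn\rangle=-1$. Then $W$ has signature $(n,2)$, and the quadric $\langle x,x\rangle=-1$ in~$W$ is the anti-de Sitter space. For $|u|<\lambda_m^{-1}$, all vectors $\bn+ua$, $a\in\CA(N)$, are non-isotropic, and the proofs of Lemma~\ref{lem_R}, Theorem~\ref{theorem_rule}, and Lemma~\ref{lem_equiv} apply without change. We obtain representations $\rho_u^-\colon\Gamma\to\SO_0(n,2)$ and equivariant maps of~$\HH^n$ to the anti-de Sitter space that are isometric on the cells and have the same creases as~$f_u$.

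\begin{cor}
The representations~$\rho_u^-$, $|u|<\lambda_m^{-1}$, are holonomies of globally hyperbolic anti-de Sitter spacetimes with compact Cauchy hypersurfaces. Their characters are non-constant on any interval of the parameter.
\end{cor}

\begin{proof}
By a theorem of Barbot~\cite{Bar15}, every representation in the connected component of the inclusion in $\Hom(\Gamma,\SO_0(n,2))$ is such a holonomy. This gives the first assertion.

We have $R_u(a)=r_{\bn'+a}\,r_{\bn'}$, where $\bn'=\bn/u$ has scalar square $\pm u^{-2}$. Hence, for each $\gamma\in\Gamma$, there is a rational function~$\chi_\gamma$ such that $\tr\rho_u(\gamma)=\chi_\gamma(u^2)$ and $\tr\rho^-_u(\gamma)=\chi_\gamma(-u^2)$. Assume that all functions~$\chi_\gamma$ are constant. Then $\rho_u(\gamma)$ has the same eigenvalues as~$\gamma$, and so the same translation length. The $1$-Lipschitz equivariant map~$f_u$ is then isometric on the axis of every element of~$\Gamma$. By density of the axes, it is isometric on every geodesic, which contradicts Lemma~\ref{lem_depth}.
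\end{proof}

\begin{remark}
The proof of Theorem~\ref{theorem_semi} uses that a folding does not increase distances. This fails in the anti-de Sitter space, and we do not claim analogues of properties~(ii) and~(iii) for~$\rho_u^-$.
\end{remark}

\end{document}
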